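\documentclass{amsart}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\intg}{\mathbb{Z}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cplx}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Ja}{\mathcal{J}}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\GO}{\mathrm{G/O}}
\newcommand{\TopO}{\mathrm{Top/O}}
\newcommand{\GTop}{\mathrm{G/Top}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\interi}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Quad}{\operatorname{Quad}}
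\newcommand{\Tate}{\operatorname{Tate}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\colim}{\operatorname{colim}}

\begin{document}

\title[Field Theory, Surgery, and Exotic Smooth Structures]{Finite-Dimensional Topological Field Theory, Surgery, and Exotic Smooth Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{57R56, 57R67, 57R55, 57R65, 19J25.}

\keywords{Topological quantum field theories, smooth structures, surgery obstruction groups, finite rings, fake tori.}

\begin{abstract}
Banagl constructed a topological field theory (TFT) with infinitely generated state modules
that detects exotic spheres, whereas Gripaios and Randal-Williams showed that finite-dimensional
TFTs miss the Milnor sphere. We determine what finite-dimensional TFTs with a background map
see of the structure set of any closed oriented manifold of odd dimension at least $5$.
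Nothing is assumed about the fundamental group or about semisimplicity.
A homotopy equivalence escapes all such theories if and only if it is normally cobordant to the
identity with Whitehead torsion and surgery obstruction vanishing over every finite quotient
of the group ring. In even dimensions this condition is necessary, and eight times any
surgery obstruction acts undetectably. In particular, no finite-dimensional TFT detects a
fake $5$-torus, and every $(4k+3)$-manifold, $k\geq 1$, with torsion in its fundamental group
belongs to an infinite family of pairwise nonhomeomorphic manifolds on which all these theories agree.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{banagl}, Banagl asks whether the gluing law of a topological field theory (TFT)
is compatible with sensitivity to exotic smooth structure. He constructs a positive TFT,
defined over semirings, and extracts from it an invariant that separates every exotic sphere of
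dimension at least $5$ from the standard one. The state modules of that theory are infinitely
generated. Atiyah's axioms \cite{atiyah} force finite-dimensional state spaces, and then the
answer is different: Gripaios and Randal-Williams \cite{grw} proved that no such theory detects the
Milnor sphere, although by Reutter and Schommer-Pries \cite{rsp} some other exotic spheres are detected.
The present paper locates the dividing line for all closed oriented manifolds of
odd dimension at least $5$.\\

Let $X$ be a closed, connected, oriented, smooth manifold of dimension $d\geq 5$ with fundamental
group $\pi$. In surgery theory, a structure on $X$ is an orientation preserving homotopy
equivalence $h:M\to X$ from a closed smooth manifold; exotic smoothings are the case where $h$ is a
homeomorphism. Since $h$ is part of the data, we evaluate on $(M,h)$ those TFTs whose manifolds
carry a background map to $X$. We allow any linear symmetric monoidal target category with
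finite-dimensional morphism spaces, over any field. Call $h$ \emph{invisible} if
\[ Z(M,h)=Z(X,\id) \]
for all such theories $Z$. This implies $Z(M)=Z(X)$ for every oriented TFT in Atiyah's sense.

The answer involves the finite rings $R=(\intg/m)[\bar\pi]$, where $\bar\pi$ runs through the
finite quotients of $\pi$. Our main result (Theorem \ref{thm.main}) is the following.

\emph{If $d$ is odd, then $h$ is invisible if and only if there is a normal cobordism $W$ from
$\id_X$ to $h$ such that, for every $R$, the Whitehead torsion and the surgery obstruction satisfy}
\[ \tau_R(h)=0\in \Wh(R), \qquad \sigma_R(W)=0\in L^s_{d+1}(R). \]

Thus field theories see the entire normal invariant, and they see exactly as much of the Wall group as
finite rings do. If $b_1(X)=0$, the detecting theories can be taken to have values in complex super
vector spaces. If $\pi_i(X)$ is finite for all $i<d$, as for spherical space forms, then the
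background map can be dropped too (Theorem \ref{thm.nobackground}). We do not know whether super
vector spaces suffice when $b_1(X)>0$.

In even dimensions our answer is incomplete. The displayed condition is still necessary, and we show
that $8L^s_{d+1}(\intg\pi)$ acts invisibly. For simple homotopy equivalences this leaves a group of
exponent at most $8$ undecided.\\

Here are some consequences, proved in Section \ref{sec.exotic}.
Every smooth manifold homotopy equivalent to $T^5$ has the same partition functions as $T^5$, and
there are undetectable exotic tori in every dimension $d\geq 5$ (Corollary \ref{cor.tori}).
If $d\equiv 3 \pmod 4$ and $\pi$ has torsion, then infinitely many pairwise nonhomeomorphic
manifolds have the same partition functions as $X$ (Corollary \ref{cor.infinite}).
In every dimension $d\geq 5$, a smoothing of odd order in $[X,\TopO]$ is invisible precisely when its
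normal invariant vanishes (Corollary \ref{cor.oddorder}). On a simply connected manifold, the only
invisible structures are connected sums with Milnor spheres (Corollary \ref{cor.simplyconn}).
On the other hand, TFTs separate infinitely many of Cappell's fake connected sums of projective
spaces (Example \ref{ex.cappell}).\\

Most earlier work in high dimensions restricts the class of theories. Kreck and Teichner \cite{kreckteichner} study
unitary theories and show that they separate simply connected $5$-manifolds. Reutter and
Schommer-Pries \cite{rsp} show that even-dimensional semisimple theories see exactly the stable
diffeomorphism type, under a finiteness condition on the manifold. Novey \cite{novey} finds manifolds
of different homotopy types on which all theories satisfying a semisimplicity hypothesis agree.
The closest result to ours is that of \cite{grw}, which needs no such hypothesis: connected sum with
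an element of $bP_{4k}$ is never detected. Its proof builds on Krannich, Kupers and Mezher \cite{kkm}
and Krannich and Randal-Williams \cite{krw}, and ultimately on Deligne's theorem \cite{deligne} that certain
central extensions of symplectic groups are not residually finite.\\

Our proof of invisibility does not use Deligne's theorem. For the Milnor sphere it runs as follows.
That sphere is surgery on a link with linking matrix $E_8$. The matrix can be altered by
regluing along one fixed hypersurface, which encloses the link. As in Mal'cev's argument used in \cite{grw},
one may assume that the regluings act on the state space through a finite group. Then the linking matrix
matters only modulo some integer, and $E_8$ is hyperbolic modulo every integer.
Section \ref{sec.twisting} carries this out over an arbitrary group ring, using the algebra of Section \ref{sec.forms}.

For the converse, we construct TFTs from Boolean invariants that can be computed with finitely
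many states on each hypersurface (Section \ref{sec.recognizable}). As in \cite{banagl}, summing over
fields in the Boolean semiring raises no question of measure. The states are chain complexes over $R$
with a normal structure in the sense of Weiss \cite{weiss}, reviewed in Section \ref{sec.complexes}.
A manifold can have infinitely many bundle maps to $X$, and in Section \ref{sec.detection} we
replace them by a finite set of fields, using a power map of $\GO$.\\

\textbf{General Notation.}
Manifolds are compact, smooth and oriented, and homotopy equivalences between closed manifolds preserve orientation.
The letters $X$, $d$, $\pi$ keep the meaning given above, $\nu$ is the stable normal bundle of $X$, and
$\Lambda=\intg\pi$ carries the involution $g\mapsto g^{-1}$. The unit interval is $I$.
Closed $(d-1)$-manifolds are named $Y$. A normal cobordism starting at $\id_X$ is regarded as a
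cobordism with a map to $X$ covered by a stable bundle map to $\nu$.
We use the surgery exact sequence as in \cite{wall}, and write $\sigma\cdot X$ for the structure obtained
by letting $\sigma\in L^s_{d+1}(\Lambda)$ act on $\id_X$.

\section{Field Theories and Recognizable Sets}
\label{sec.recognizable}

This section reduces the construction of field theories to a finiteness property of sets of
closed manifolds.

Given a fibration $B\to\BSO$, a $B$-manifold is a manifold with a lift of its stable normal bundle
to $B$. Let $\Bord(B)$ be the category of closed $(d-1)$-dimensional $B$-manifolds and
$B$-cobordisms, taken up to diffeomorphism and homotopy of structures relative to the boundary.
For $B=X\times\BSO$ we speak of manifolds and theories \emph{over $X$}; this is the setting of
Turaev's homotopy field theories \cite{turaev}.

\begin{defn}
A \emph{finite-dimensional TFT} is a symmetric monoidal functor from $\Bord(B)$ to a
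linear symmetric monoidal category, over some field, whose morphism spaces are
finite-dimensional. A homotopy equivalence $h:M\to X$ is \emph{invisible} if $Z(M,h)=Z(X,\id)$
for every finite-dimensional TFT $Z$ over $X$.
\end{defn}

Theories with values in vector spaces or super vector spaces are included, since their state spaces are
dualizable. After linearization, so are theories whose target has finite morphism sets.

A \emph{filling} of $Y$ is a morphism $\varnothing\to Y$, and a \emph{cofilling} is a morphism
$Y\to\varnothing$. The next definition is borrowed from the Myhill--Nerode theorem of automata theory,
in the form used for graphs by Courcelle \cite{courcelle}.

\begin{defn}
Let $\Pa$ be a set of isomorphism classes of closed $d$-dimensional $B$-manifolds.
Two fillings $A,A'$ of $Y$ are \emph{$\Pa$-equivalent} if
\[ A\cup_Y U\in\Pa \quad\Longleftrightarrow\quad A'\cup_Y U\in\Pa \]
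for every cofilling $U$. We call $\Pa$ \emph{recognizable} if every $Y$, connected or not, has only
finitely many equivalence classes of fillings.
\end{defn}

Finite intersections of recognizable sets are recognizable. The next operation is a Boolean state sum.

\begin{lemma} \label{lem.forget}
Let $B'\to B$ be a fibration such that every closed $(d-1)$-dimensional $B$-manifold has finitely many
homotopy classes of lifts to $B'$. Then the image of a recognizable set of $B'$-manifolds is a
recognizable set of $B$-manifolds.
\end{lemma}
\begin{proof}
Let $Y_1,\ldots,Y_r$ represent the lifts of $Y$. For a filling $A$ of $Y$ and each $i$, record which
equivalence classes of fillings of $Y_i$ contain a lift of $A$. There are finitely many possible records.
Any lift of $A\cup_Y U$ can be deformed so that it restricts to some $Y_i$. Hence the record of $A$,
together with $U$, decides whether $A\cup_Y U$ has a lift in the given set.
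\end{proof}

Part (1) below is the universal construction of \cite{bhmv}. In part (2), fermions are used to
cancel cycles, as in the fermionic description of spanning forests \cite{forests}.

\begin{prop} \label{prop.tft}
Let $\Pa$ be a recognizable set of nonempty connected manifolds. Put $z(M)=1$ if every component
of $M$ lies in $\Pa$, and $z(M)=0$ otherwise.
\begin{enumerate}
\item The function $z$ is the partition function of a finite-dimensional TFT over $\cplx$.
\item If all members of $\Pa$ have $b_1=0$, then $z$ is the partition function of a TFT with values in
finite-dimensional complex super vector spaces.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For a filling $A$ of $Y$, record the value of $z$ on its closed part, the partition of $\pi_0(Y)$
defined by its other components, and the $\Pa$-equivalence class of every union of those components.
This finite record determines $z(A\cup_Y U)$ for every $U$. So the pairing that $z$ defines between
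fillings and cofillings has finite rank. Linearize $\Bord(B)$, regard morphisms $Y_0\to Y_1$ as fillings
of $-Y_0\sqcup Y_1$, and divide by the radicals of these pairings. The radicals form a tensor ideal.
The quotient has finite-dimensional morphism spaces, and a closed manifold $M$ becomes the
scalar $z(M)$ because $z$ is multiplicative.

(2) For connected $Y$, let $V(Y)$ be the span of its connected fillings modulo the radical of the pairing with
connected cofillings. It is finite-dimensional, and the connected cofillings span its dual.
For a connected cobordism $U:\bigsqcup Y_i\to\bigsqcup Y'_j$, with all $Y_i$ and $Y'_j$ connected, define
\[ t(U):\bigotimes_i V(Y_i)\longrightarrow\bigotimes_j V(Y'_j) \]
by its matrix coefficients: cap each boundary component with a separate connected manifold and apply $z$.
This is well defined, since capping all components but one leaves a connected filling or cofilling.
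For the same reason, gluing two connected cobordisms along a \emph{single} component corresponds to
contracting their tensors. Cylinders give identity maps. If $U$ contains a nonseparating closed two-sided hypersurface,
then every capping has $b_1>0$, so $t(U)=0$.

Give $H=H^*(T^2;\cplx)$ the even trace $\epsilon$ with value $1$ on both the unit and the top class. This is a
supercommutative Frobenius algebra, and so defines a two-dimensional TFT $T$ with $T(S^2)=1$.
Its handle element $w$ satisfies $\epsilon(wa)=\operatorname{str}(a\cdot{})$ for all $a\in H$.
This supertrace is zero, because $a$ is a scalar plus a nilpotent element and $H$ has superdimension zero.
Thus $w=0$, and $T$ vanishes on connected surfaces of positive genus.

Set $Z(Y)=V(Y)\otimes H$ for connected $Y$, with $V(Y)$ even. For connected $U$ set $Z(U)=t(U)\otimes T(U^\flat)$,
where $U^\flat$ is the connected surface of genus zero with the same incoming and outgoing sets of
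components. Extend by tensor products over components. To check functoriality, consider one component
of a composite and the graph that records how its pieces are glued. If the graph is a tree, then
both $t$ and $T$ compose correctly. If it has a cycle, then the composite of the $T$-factors is zero.
In that case the component contains a nonseparating hypersurface, so its $t$-factor is zero as well.
\end{proof}

\section{Quadratic Forms over Finite Rings}
\label{sec.forms}

We collect the algebra that will be needed. By a \emph{finite quotient} of $\Lambda$ we mean a ring
$R=(\intg/m)[\bar\pi]$, where $m\geq 2$ and $\bar\pi$ is a finite quotient of $\pi$. These rings form a directed
system, and every two-sided ideal of finite index in $\Lambda$ contains the kernel of some $\Lambda\to R$.
We put $\Wh(R)=K_1(R)/\pm\bar\pi$, a finite group, and call an equivalence of based complexes
\emph{simple} if its torsion vanishes there. The groups $L^s_*(R)$ are the cobordism groups of
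simple quadratic Poincar\'e complexes \cite{ranicki1}.

For a sign $\varepsilon$, the $\varepsilon$-quadratic forms on $\Lambda^n$ are the elements of
\[ Q_n(\Lambda)=M_n(\Lambda)/\{\chi-\varepsilon\chi^*\}, \]
and likewise for other rings with involution. An even-dimensional $L^s$-group is the Witt group of simple
based forms. A form represents zero if and only if it becomes simply isomorphic to a standard
hyperbolic form after adding hyperbolic planes.

\begin{lemma} \label{lem.e8}
For every $m$, the quadratic form $E_8$ is congruent modulo $m$ to a form that is hyperbolic over $\intg$.
\end{lemma}
\begin{proof}
An even unimodular lattice over the $p$-adic integers is determined by its rank and determinant.
So $E_8$ is hyperbolic over every $\intg_p$. An isometry has determinant $\pm1$, and interchanging the
basis vectors of one hyperbolic plane changes the sign. Now use the surjectivity of
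$SL_8(\intg)\to SL_8(\intg/m)$.
\end{proof}

\begin{lemma} \label{lem.lfinite}
The groups $L^s_*(R)$ are finite and are annihilated by $8$.
\end{lemma}
\begin{proof}
The undecorated quadratic $L$-groups of $R$ are those of its semisimple quotient, and these are
finite \cite{wallherm}. The Rothenberg sequence and the finiteness of $\Wh(R)$ give the first claim.
The Witt ring of symmetric forms over $\intg$ acts by tensor product, so $8\sigma=E_8\otimes\sigma$.
This class vanishes by Lemma \ref{lem.e8}.
\end{proof}

In the next lemma it is important that the rank does not have to grow with $R$.

\begin{lemma} \label{lem.approx}
Let $\psi\in Q_n(\Lambda)$, $n\geq 4$. Suppose that $\psi\otimes R$ is simple and represents zero in the $L^s$-group of $R$.
Then $\psi$ has the same image in $Q_n(R)$ as a form that is simply isomorphic over $\Lambda$ to the
standard hyperbolic form.
\end{lemma}
\begin{proof}
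For some $r$, the sum of $\psi\otimes R$ and $r$ hyperbolic planes has a simple isometry $e$ to a standard hyperbolic form.
We use the following case of \cite[Ch.~IV, \S3]{bass}: over a finite ring, the elementary isometries of a sum of at least
three hyperbolic planes act transitively on its hyperbolic pairs. Elementary isometries are simple.
So if $r>0$, we can arrange that $e$ is the identity on the last plane and pass to
orthogonal complements. Thus we may take $r=0$. Since $R$ is semilocal, $GL_n(R)/E_n(R)=K_1(R)$.
Hence $e$ is a product of elementary matrices and a diagonal matrix with entries in $\pm\bar\pi$.
It therefore lifts to a simple automorphism of $\Lambda^n$. Pull back the standard hyperbolic form along this lift.
\end{proof}

\section{Chain Complexes with Normal Structure}
\label{sec.complexes}

A surgery obstruction is defined on the kernel of a map of degree one, and a piece cut out of the
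source has no such kernel. We therefore need a structure on chain complexes that is defined for every piece
and from which the obstruction can be recovered after gluing. This is Weiss's theory of chain bundles \cite{weiss}, which
we phrase in the language of quadratic functors \cite{nine}.

Fix a finite quotient $R$. Complexes are bounded complexes of finitely generated based free $R$-modules,
and $\otimes$ is taken over $R$ by means of the involution. We regard complexes of abelian groups as
spectra. Limits, colimits and quotients are meant in the homotopical sense.

\subsection{$X$-Complexes}

For a complex $C$ there is a fiber sequence
\[ \Quad(C)\longrightarrow\Sym(C)\longrightarrow\Tate(C), \]
consisting of the homotopy orbits, the homotopy fixed points and the Tate construction of the flip on $C\otimes C$.
The functor $\Tate$ is exact.

Let $x\mapsto R_x$ be the canonical local system of free rank one modules on $X$. For a finite complex $V$ over $X$,
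let $C(V)$ be its chain complex with these coefficients, and put $D=C(X)=\colim_x R_x$.
Regard $\nu$ as a local system of spectra $\nu_x\simeq S^0$, and write $V^\nu$ for its Thom spectrum over $V$.
The orientation and the element $1\otimes 1$ define maps
\[ u_x:\nu_x\longrightarrow\intg\longrightarrow\Sym(R_x), \]
natural in $x$. By exactness of $\Tate$, these induce maps $\Hom(R_x,C)\wedge\nu_x\to\Tate(C)$.
The orientation identifies the source with $C\otimes R_x$. Taking the colimit over $X$ gives a
natural transformation $\gamma:C\otimes D\to\Tate(C)$. We put
\[ \Xi(C)=\Sym(C)\times_{\Tate(C)}(C\otimes D). \]
There is a fiber sequence
\begin{equation} \label{equ.fiber}
\Quad(C)\longrightarrow\Xi(C)\longrightarrow C\otimes D,
\end{equation}
so all homotopy groups of $\Xi(C)$ are finite.

\begin{defn}
An $n$-dimensional \emph{$X$-complex} is a complex $C$ with a map $S^n\to\Xi(C)$ whose underlying duality map
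$C^{n-*}\to C$ is a simple equivalence. The component $\lambda:D^{n-*}\to C$ in $C\otimes D$ is its
\emph{linear part}. A \emph{null-cobordism} is a map $C\to E$ with a null-homotopy of $S^n\to\Xi(E)$,
such that the induced map $E^{n+1-*}\to E/C$ is a simple equivalence.
\end{defn}

Cobordisms, triads and gluing are defined as for any quadratic functor \cite{ranicki1,nine}.
All these operations are formed from mapping cones, so bases are carried along.
Equivalences of $X$-complexes are required to be simple. Let $\LL_n$ be the cobordism group of
$n$-dimensional $X$-complexes.

By the construction of $\gamma$, the map $u_x$ lifts naturally to $\Xi(R_x)$, with linear part
$\nu_x\to\intg\to R_x\otimes R_x\to R_x\otimes D$. Taking colimits yields maps
\[ V^\nu\longrightarrow\Xi(C(V)), \]
natural in $V$, which refine the symmetric construction. Now let $V$ be an $n$-manifold with a
\emph{spherical structure}, that is, a map $g:V\to X$ and an oriented stable fiber homotopy equivalence
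$\nu_V\simeq g^*\nu$. If $V$ is closed, its Pontrjagin--Thom map $S^n\to V^\nu$ makes $C(V)$ an $X$-complex,
whose linear part is the Umkehr map of $g$. In general, $C(V)$ becomes a null-cobordism of $C(\partial V)$.
By naturality, these assignments commute with gluing.

\begin{lemma} \label{lem.finitetypes}
Let $J$ be the radical of $R$. Given an $X$-complex $C$ and a bound $b$, there are only finitely many equivalence
classes of null-cobordisms $C\to E$ with $E$ concentrated in degrees $0,\ldots,d$ and $|H_*(E;R/J)|\leq b$.
\end{lemma}
\begin{proof}
The complex $E$ is equivalent to a minimal complex, whose terms are the projective covers of the modules $H_i(E;R/J)$.
Since $R$ is finite, there are finitely many homotopy types, and finitely many simple homotopy types
because $\Wh(R)$ is finite. For each of them there are finitely many homotopy classes of maps $C\to E$.
For each map, the classes of null-homotopies form the empty set or a torsor under a homotopy group of $\Xi(E)$.
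\end{proof}

\subsection{Recovering the Surgery Obstruction}

Call a $d$-dimensional $X$-complex \emph{standard} if its linear part is a simple equivalence.
For instance, $C(X)$ is standard. If $h:M\to X$ is a homotopy equivalence with a spherical structure,
then $C(M)$ is standard if and only if the image $\tau_R(h)\in\Wh(R)$ of its Whitehead torsion vanishes.

Let $E$ be a cobordism between standard complexes $C_0$ and $C_1$, and put $\partial E=C_0\oplus C_1$.
It has a structure $S^{d+1}\to\Xi(E/\partial E)$ with linear part $\lambda:D^{d+1-*}\to E/\partial E$.
Let $K(E)$ be the cone of $\lambda$. The image of this structure in $\Xi(K(E))$ has a canonically
null-homotopic linear part. By (\ref{equ.fiber}), it defines a quadratic structure on $K(E)$.

\begin{lemma} \label{lem.kernel}
The quadratic complex $K(E)$ is simple Poincar\'e. Its class $\sigma(E)\in L^s_{d+1}(R)$ vanishes on
mapping cylinders of equivalences, is additive under composition, and is invariant under
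cobordism relative to the boundary.
\end{lemma}
\begin{proof}
The map $\lambda$ is dual to a map $E\to D$ that restricts to a simple equivalence on each end.
Its fiber $K'$ is the dual of $K(E)$, and the duality map is the composite
$K'\to E\to E/\partial E\to K(E)$. Since $K'\to E/C_0$ is a simple equivalence, there is a cofiber sequence
\[ K'\longrightarrow E/\partial E\longrightarrow\Sigma C_1. \]
The composite of $\lambda$ with the second map is, up to sign, the suspended linear part of $C_1$, which
is a simple equivalence. Hence so is $K'\to K(E)$. For a mapping cylinder, $K'$ is simply contractible.

Next consider a triad whose three faces are cobordisms $E_{01},E_{12},E_{02}$ between standard complexes.
Its linear part is a map from the chain complex of the triad $X\times\Delta^2$. Taking cones on every
face gives a quadratic triad, which is simple Poincar\'e by the same argument and has simply contractible corners.
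Thus $\sigma(E_{02})=\sigma(E_{01})+\sigma(E_{12})$. This contains both remaining claims.
\end{proof}

We obtain a homomorphism
\[ s:\LL_{d+1}\longrightarrow L^s_{d+1}(R),\qquad s(P)=\sigma(C(X\times I)\oplus P). \]
If $E$ is a cobordism from $C(X)$ to itself and $\overline{E}$ is the result of gluing its two ends, then
$E$ is cobordant relative to the boundary to $C(X\times I)\oplus\overline{E}$. Therefore
\begin{equation} \label{equ.closure}
s(\overline{E})=\sigma(E).
\end{equation}

\begin{prop} \label{prop.ranicki}
Let $W$ be a normal cobordism from $\id_X$ to a homotopy equivalence $h$ with $\tau_R(h)=0$.
Then $K(C(W))$ is Ranicki's quadratic kernel \cite{ranicki2} of $W\to X\times I$, with coefficients in $R$.
\end{prop}
\begin{proof}
For a finite parametrized spectrum $\mathcal{E}$ over $X$, let $C(\mathcal{E})$, $C(\mathcal{E};\intg)$ and $\Th(\mathcal{E})$
be the colimits of $\mathcal{E}_x\wedge R_x$, of $\mathcal{E}_x\wedge\intg$ and of $\mathcal{E}_x\wedge\nu_x$.
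The symmetric construction followed by $\Sym\to\Tate$ commutes with suspension, so it extends to a
natural map $C(\mathcal{E};\intg)\to\Tate(C(\mathcal{E}))$. The two composites
\[ \Th(\mathcal{E})\to C(\mathcal{E};\intg)\to\Tate(C(\mathcal{E})),\qquad
   \Th(\mathcal{E})\to C(\mathcal{E})\otimes D\stackrel{\gamma}{\to}\Tate(C(\mathcal{E})) \]
are transformations of exact functors. On points $x\in X$ both are given by $u_x$, so they are naturally homotopic.
On suspension spectra, this homotopy is the one that defines $V^\nu\to\Xi(C(V))$.

By Atiyah duality for $X$, the Pontrjagin--Thom class of $W$ is a parametrized Umkehr map $f^!$ from the suspension spectrum of
$(X\times I,\partial)$ to that of $(W,\partial W)$, and $f^!$ carries one Pontrjagin--Thom class to the other.
Let $\mathcal{E}$ be its cone, so that $C(\mathcal{E})=K(C(W))$. The class of $W$ has a canonical null-homotopy in $\Th(\mathcal{E})$.
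Both quadratic structures consist of the symmetric structure of $W$, pushed to $C(\mathcal{E})$, and a null-homotopy of its Tate image.
Ranicki's quadratic construction on $f^!$ obtains that null-homotopy from the first composite, and ours obtains it from the second.
\end{proof}

We write $\sigma_R(W)=\sigma(C(W))$. If $h$ is simple, this is the image in $L^s_{d+1}(R)$ of Wall's
obstruction, by \cite{ranicki2}. In any case it is natural in $R$.

\begin{defn} \label{def.proftrivial}
A homotopy equivalence $h:M\to X$ is \emph{profinitely trivial} if there is a normal cobordism $W$ from
$\id_X$ to $h$ such that $\tau_R(h)=0$ and $\sigma_R(W)=0$ for every finite quotient $R$.
\end{defn}

\section{The Detecting Theories}
\label{sec.detection}

We shall show that a homotopy equivalence which is not profinitely trivial is separated from the identity
by a recognizable set. The parity of $d$ plays no role in this section.

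\subsection{Fields}

The space $\GO$ classifies stable vector bundles with a fiber homotopy trivialization.
It is a simply connected infinite loop space under Whitney sum, and $\GO\to\BSO$ is a rational equivalence.
Let $[k]$ denote its $k$-th power map, $k\geq 1$. A \emph{$k$-structure} on a manifold $g:V\to X$ consists of a map
$\eta:V\to\GO$ and an oriented stable isomorphism between $\nu_V$ and the sum of $g^*\nu$ with the bundle underlying $[k]\eta$.
The relevant map $X\times\GO\to X\times\BSO$ has a fiber with finite homotopy groups.
Hence every manifold over $X$ has only finitely many $k$-structures up to homotopy.

The trivialization of $[k]\eta$ turns a $k$-structure into a spherical structure. It also identifies the
bordism groups of $k$-structures with the finitely generated groups
\begin{equation} \label{equ.bordism}
\pi_n(X^\nu\wedge\GO_+)=\pi_n(X^\nu)\oplus\pi_n(X^\nu\wedge\GO).
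\end{equation}
The first summand is the bordism group of normal maps to $(X,\nu)$, for which $\eta$ is constant.
From now on we take $k=8\cdot d!$, write $\Omega_n$ for the group (\ref{equ.bordism}), and give $X$ its tautological structure.

\begin{lemma} \label{lem.fields}
\textup{(1)} The composite $\Omega_{d+1}\to\LL_{d+1}\stackrel{s}{\to}L^s_{d+1}(R)$ vanishes on the second summand of \textup{(\ref{equ.bordism})}.

\textup{(2)} Let $h:M\to X$ be a homotopy equivalence with a $k$-structure such that $[M]=[X]$ in $\Omega_d$.
After a homotopy of the structure, $\eta$ is constant and there is a normal cobordism from $X$ to $M$.
\end{lemma}
\begin{proof}
(1) The composite factors through the bordism group of $1$-structures, by the map that $[k]$ induces on (\ref{equ.bordism}).
The stable self-maps of $\GO_+$ form a ring under convolution, in which $[k]$ is the $k$-th power of the identity map.
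Write the identity map as $1+y$, where the unit $1$ is the projection to the base point. Then
\[ [k]=1+\sum_{i\geq 1}\binom{k}{i}y^i. \]
The unit acts as zero on the second summand. The power $y^i$ factors through $(\GO)^{\wedge i}$, so it acts as zero in
degree $d+1$ when $i>d$. For $1\leq i\leq d$, the coefficient $\binom{k}{i}=\frac{k}{i}\binom{k-1}{i-1}$ is divisible by $8$.
The claim follows from Lemma \ref{lem.lfinite}.

(2) The spherical structure identifies $X^\nu$ with the Thom spectrum of $\nu_M$. By Atiyah duality, the second
summand of $\Omega_d$ becomes the group of stable maps $M_+\to\GO$, and the component of $[M]$ in it is
the stable class of $\eta$. So $\eta$ is stably null-homotopic. An infinite loop space is a retract of its
stabilization $\Omega^\infty\Sigma^\infty$, and therefore $\eta$ is null-homotopic. Equality of the first components now
gives the normal cobordism.
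\end{proof}

\subsection{A Relative Bordism Invariant}

Let $\Omega^{\mathrm{rel}}$ be the relative group in the exact sequence
\[ \Omega_{d+1}\longrightarrow\LL_{d+1}\longrightarrow\Omega^{\mathrm{rel}}\longrightarrow\Omega_d\longrightarrow\LL_d. \]
Its elements are represented by closed $d$-manifolds with a $k$-structure and a null-cobordism of their $X$-complex.
Let $\Omega'$ be its quotient by the image of $\ker s$. Then
\begin{equation} \label{equ.omegaprime}
0\longrightarrow s(\LL_{d+1})/s(\Omega_{d+1})\longrightarrow\Omega'\longrightarrow\Omega_d
\end{equation}
is exact. The left-hand group is finite by Lemma \ref{lem.lfinite}, so $\Omega'$ is finitely generated.

The mapping cylinder of an equivalence of $X$-complexes $e:C(M)\to C(M')$ is a null-cobordism of
$C(M\sqcup -M')$. It defines a class $c(e)\in\Omega'$, and $c$ is additive under composition.

\begin{lemma} \label{lem.local}
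Let $A,A'$ be fillings of $Y$, all with $k$-structures, and let $e:C(A)\to C(A')$ be an equivalence of null-cobordisms of $C(Y)$.
For a cofilling $U$, let $e_U:C(A\cup U)\to C(A'\cup U)$ be its extension by the identity.
Then $c(e_U)$ does not depend on $U$.
\end{lemma}
\begin{proof}
Given $U$ and $U'$, attach $A\times I$, $U\times I$, $A'\times I$ and $U'\times I$, in this cyclic order, to alternate
sides of the product of $Y$ with an octagon. The result is a bordism from $(A\cup U)\sqcup -(A'\cup U)$ to
$(A\cup U')\sqcup -(A'\cup U')$. Hence $c(e_U)-c(e_{U'})$ is, up to sign, the image of the element of $\LL_{d+1}$ obtained by
closing up the complex of this bordism with $e_U$ and $e_{U'}$.
Applying $e$ on the piece $A\times I$ identifies that closed complex with the one obtained for $A=A'$ and $e=\id$.
The latter is the complex of a closed manifold with a $k$-structure, so its image in $\Omega'$ is zero.
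\end{proof}

For an integer $r\geq 1$, let $\Pa(R,r)$ be the set of closed $d$-manifolds $M$ over $X$ that admit a $k$-structure and an
equivalence $e:C(M)\to C(X)$ with $c(e)\in r\Omega'$. It contains $(X,\id)$.
Its members have the $\intg/m$-homology of $X$, and in particular are connected.

\begin{prop} \label{prop.recognizable}
The set $\Pa(R,r)$ is recognizable.
\end{prop}
\begin{proof}
By Lemma \ref{lem.forget}, it suffices to treat the corresponding set $\Pa$ of manifolds with a chosen $k$-structure.
Fix $Y$. The fillings that occur in no member of $\Pa$ are all equivalent. For any other filling $A$, the
Mayer--Vietoris sequence gives
\[ |H_i(A;R/J)|\leq |H_i(Y;R/J)|\cdot|H_i(X;R/J)|. \]
By Lemma \ref{lem.finitetypes}, the null-cobordisms $C(A)$ fall into finitely many equivalence classes.
In each class choose a filling $A_0$, and for each $A$ in that class choose an equivalence $e_A:C(A)\to C(A_0)$.
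By Lemma \ref{lem.local}, $c_A=c((e_A)_U)$ is independent of $U$.
By additivity, $A\cup U$ lies in $\Pa$ if and only if there is an equivalence $e:C(A_0\cup U)\to C(X)$ with
$c(e)+c_A\in r\Omega'$. So the $\Pa$-equivalence class of $A$ is determined by $A_0$ and the image of
$c_A$ in the finite group $\Omega'/r\Omega'$.
\end{proof}

\begin{thm}[Detection] \label{thm.detection}
Suppose that the homotopy equivalence $h:M\to X$ is not profinitely trivial. Then $(M,h)\notin\Pa(R,r)$ for some $R$ and $r$.
If $b_1(X)=0$, they can be chosen so that all members of $\Pa(R,r)$ have $b_1=0$.
\end{thm}
\begin{proof}
There are finitely many $k$-structures on $(M,h)$. For each one with $[M]=[X]$, choose a normal cobordism $W_i$ as in
Lemma \ref{lem.fields}(2). Choose finitely many closed normal maps $P_l$ that represent all elements of $\pi_{d+1}(X^\nu)/8$.
None of the finitely many cobordisms $W_i\sqcup P_l$ satisfies Definition \ref{def.proftrivial}.
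Since the finite quotients form a directed system, there is a single $R$ such that
\begin{equation} \label{equ.choice}
\tau_R(h)\neq 0,\qquad\text{or}\qquad \sigma_R(W_i\sqcup P_l)\neq 0 \ \text{ for all } i,l.
\end{equation}
If $b_1(X)=0$, we also take $m$ divisible by a prime $p$ with $H_1(X;\intg/p)=0$. This secures the last assertion.
Choose $r$ so that $r\Omega'$ is torsion-free and so that none of the finitely many nonzero
differences $[M]-[X]$ lies in $r\Omega_d$.

Assume that $(M,h)\in\Pa(R,r)$, by means of some $k$-structure and some $e$. Then $C(M)$ is standard, so $\tau_R(h)=0$.
Moreover $[M]-[X]\in r\Omega_d$, so $[M]=[X]$ and the structure belongs to some $W_i$.
By (\ref{equ.omegaprime}), $c(e)$ is a torsion element of $r\Omega'$, and hence zero.
On the other hand, $\pm c(e)$ is the image of the closed complex obtained from $C(W_i)$ by gluing its ends along $e$.
By (\ref{equ.closure}) and (\ref{equ.omegaprime}), it follows that $\sigma_R(W_i)\in s(\Omega_{d+1})$.
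Lemmas \ref{lem.fields}(1) and \ref{lem.lfinite} now provide an $l$ with
\[ \sigma_R(W_i\sqcup P_l)=\sigma_R(W_i)+s(C(P_l))=0. \]
This contradicts (\ref{equ.choice}).
\end{proof}

\section{Twisting}
\label{sec.twisting}

We turn to invisibility. The plan is to alter a normal cobordism by regluing, in a way that a given TFT
cannot notice, until its surgery obstruction vanishes.

\subsection{Twists and Finite Quotients}

Let $W$ be a normal cobordism from $\id_X$ to $h:M\to X$ all of whose surgeries take place in the interior of a codimension zero
submanifold $\iota:N\hookrightarrow X$. Thus $W$ is obtained by attaching to $X\times I$, along $\iota$, a cobordism from $N$ to some $N'$
that is a product on the boundary $Y=\partial N$. We may assume that $W\to X$ is the projection on $X\times I$.

A \emph{twist} is an embedding $j:N\to\interi N$ together with a regular homotopy from the identity to $j$.
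Twists can be composed. Attaching along $\iota j$ instead of $\iota$ gives a cobordism $W_j$ from $X$ to
a manifold $M_j$. The regular homotopy and its derivative transport the normal map from $W$ to $W_j$.

The complement $C_j=N-\interi j(N)$ is a cobordism from $Y$ to $Y$. Map it to $N$ by the inclusion, inserting
the regular homotopy on a collar of the incoming end, and then map to $X$ by $\iota$.
In the cobordism category over $X$ we have $C_{jj'}=C_j\circ C_{j'}$ and
\begin{equation} \label{equ.mj}
M_j=(X-\interi N)\circ C_j\circ N'.
\end{equation}

\begin{lemma} \label{lem.twist}
Let $\Ja$ be a semigroup of twists such that all $C_j$, $j\in\Ja$, lie in a finitely generated group $\Gamma$ of
automorphisms of $Y$ over $X$. Let $\delta$ be a homomorphism from $\Ja$ onto an abelian group $Q$.
Suppose that $Z(M,h)\neq Z(X,\id)$ for a finite-dimensional TFT $Z$ over $X$.
Then there is a normal subgroup $\Gamma_0\subset\Gamma$ of finite index such that
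\begin{enumerate}
\item if $C_j\in\Gamma_0$, then $M_j\to X$ is not homotopic to a diffeomorphism, and
\item $Q_0=\{\delta(j)~|~C_j\in\Gamma_0\}$ is a subgroup of finite index in $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a linear functional $\mu$ with $\mu Z(M)\neq\mu Z(X)$. The group $\Gamma$ acts on the finite-dimensional
vector space $\Hom(Z(\varnothing),Z(Y))$. By (\ref{equ.mj}), $\mu Z(M_j)=f(C_jv)$ for a fixed vector $v$ and functional $f$.
Choose a basis. A finitely generated subring of the ground field contains the coordinates of $v$ and $f$,
the matrix entries of all elements of $\Gamma$, the number $\mu Z(X)$, and the inverse of $\mu Z(M)-\mu Z(X)$.
Its quotient by a maximal ideal is a finite field. Let $\Gamma_0$ be the kernel of the reduced representation.
For $C_j\in\Gamma_0$ we get $\mu Z(M_j)\equiv\mu Z(M)\not\equiv\mu Z(X)$, which proves (1).

Let $t$ be the order of $\Gamma/\Gamma_0$. The set $Q_0$ is closed under addition and contains $tQ$, so it is a subgroup.
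If $C_j$ and $C_{j'}$ have the same image in $\Gamma/\Gamma_0$, then $\delta(j)+(t-1)\delta(j')\in Q_0$, and hence
$\delta(j)-\delta(j')\in Q_0$. This proves (2).
\end{proof}

\subsection{Odd Dimensions}

Let $d=2q+1$, $q\geq 2$, and $\varepsilon=(-1)^{q+1}$. Consider a regular homotopy between two links, each consisting of $n$ framed
$q$-spheres joined to the base point of a $d$-manifold $V$. Its track in $V\times I$ has intersection and self-intersection
numbers, which form an element of $Q_n(\intg\pi_1V)$ \cite[Theorems 5.2 and 5.8]{wall}.
We call it the \emph{double point form}. It is additive under concatenation.

\begin{lemma} \label{lem.handles}
A normal cobordism $W$ from $\id_X$ to a homotopy equivalence can be changed by interior surgery so that it consists of
$X\times I$ and $n\geq 4$ handles of index $q+1$. Let $\psi\in Q_n(\Lambda)$ be its surgery kernel, in the basis given by the handles.
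If the attaching link is moved by a regular homotopy with double point form $\delta$, then $\psi$ is replaced by $\psi+\delta$.
\end{lemma}
\begin{proof}
Surgery below the middle dimension makes $W\to X$ $(q+1)$-connected. Then $W$ is $q$-connected relative to either end, and
$H_*(W,X;\Lambda)$ is a stably free module concentrated in degree $q+1$. After connected sums with $S^{q+1}\times S^{q+1}$
it is free of rank at least $4$, with a basis in the preferred simple class. Since $\dim W\geq 6$, handle trading and cancellation,
as in the proof of the $s$-cobordism theorem, leave only the $(q+1)$-handles that correspond to this basis.

The normal map provides each attaching sphere with a null-homotopy in $X$, compatible with the stable framings.
By immersion theory, this is realized by a regular homotopy from a trivial framed sphere; compare \cite[Theorem 1.1]{wall}.
The trivial disc, the track and the core of the handle form an immersed sphere representing the corresponding basis element of the kernel.
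So $\psi$ is the double point form of a regular homotopy from the trivial link to the attaching link, and the last claim follows by concatenation.
\end{proof}

\begin{thm} \label{thm.odd}
If $d$ is odd, then every profinitely trivial homotopy equivalence is invisible.
\end{thm}
\begin{proof}
Let $W$ be as in Definition \ref{def.proftrivial}, arranged as in Lemma \ref{lem.handles}. Interior surgery does not change $\sigma_R(W)$.
By Proposition \ref{prop.ranicki} and \cite{ranicki2}, the form $\psi\otimes R$ is therefore simple and represents zero for every $R$.

Join the attaching spheres $S_1,\ldots,S_n$ to the base point, add embedded loops that generate $\pi$, and let $N$ be a regular neighborhood.
It is a boundary connected sum of copies of $S^1\times D^{2q}$ and $n$ copies of $S^q\times D^{q+1}$.
Its fundamental group $F$ is free and maps onto $\pi$, and $\pi_q(N)=(\intg F)^n$.
A twist that is stationary at the base point has a double point form $\delta(j)\in Q_n(\intg F)$, which is additive under composition.
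By Lemma \ref{lem.handles}, the kernel of $W_j$ is $\psi+\iota_*\delta(j)$.

Write $E_{ab}$ for the matrix units. Let $j_+$ and $j_-$ be the twists that push a finger of $S_1$ once through $S_2$,
with $\delta(j_\pm)=\pm E_{12}$, and that do not move the handles of index at most $1$. We claim that $C_{j_\pm}$ are invertible.
The track of the cores of the $q$-handles under $j_+j_-$ or $j_-j_+$ has one cancelling pair of double points.
The Whitney trick in $N\times I$ turns it into a concordance of framed discs relative to the boundary.
In codimension $q+1\geq 3$, concordance implies isotopy \cite{hudson}. So both composites are isotopic to the identity as embeddings.
Their complements are cylinders, and a cylinder with any map to $X$ is invertible.

Dragging the foot of one summand $S^q\times D^{q+1}$ around a generator of $F$ gives a diffeomorphism of $N$,
and so does sliding one $q$-handle over another. These finitely many diffeomorphisms generate a group $\Phi$
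that fixes the base point and acts trivially on $F$. The matrices $e(\phi)$ of its action on $\pi_q(N)$ include all diagonal matrices
with entries in $F$ and all of $SL_n(\intg)$. A drag changes the base path of a sphere, and a slide adds a parallel copy of one sphere to another.
Counting double points gives
\[ \delta(\phi^{-1}j\phi)=e(\phi)^*\,\delta(j)\,e(\phi). \]
Since $\iota$ annihilates $\pi_q(N)$, the maps $\iota\phi$ and $\iota$ are homotopic. A choice of homotopy makes
$\phi|_Y$ an automorphism of $Y$ over $X$, and conjugation by it carries $C_j$ to $C_{\phi^{-1}j\phi}$.
Let $\Gamma$ be generated by $C_{j_\pm}$ and by one such automorphism for each generator of $\Phi$.
Let $\Ja$ be generated by the $\Phi$-conjugates of $j_\pm$. For $a\in\intg F$ we have
\begin{equation} \label{equ.slide}
(1+E_{21})^*\,(aE_{12})\,(1+E_{21})=aE_{12}+aE_{11}.
\end{equation}
Together with the action of diagonal and signed permutation matrices, this shows that $\delta:\Ja\to Q_n(\intg F)$ is onto.

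Suppose that $h$ is not invisible, and apply Lemma \ref{lem.twist}. As $\Gamma_0$ is normal, the subgroup $Q_0$ is
$\Phi$-invariant. Therefore $\{a~|~aE_{12}\in Q_0\}$ is a two-sided ideal of finite index in $\intg F$.
By (\ref{equ.slide}), $Q_0$ contains the class of every matrix with entries in this ideal.
The image of the ideal in $\Lambda$ contains the kernel of some $\Lambda\to R$, so
\[ \iota_*Q_0\supset\ker\big(Q_n(\Lambda)\to Q_n(R)\big). \]
By Lemma \ref{lem.approx}, there is thus a twist $j$ with $C_j\in\Gamma_0$ such that $\psi+\iota_*\delta(j)$ is simply isomorphic
to the standard hyperbolic form. Then $M_j\to X$ is a simple homotopy equivalence and $W_j$ has vanishing surgery obstruction.
By surgery and the $s$-cobordism theorem, $M_j\to X$ is homotopic to a diffeomorphism. This contradicts Lemma \ref{lem.twist}(1).
\end{proof}

\subsection{Even Dimensions}

In even dimensions, surgery obstructions are represented by Lagrangians, which do not vary in an additive group.
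We can still vary a symmetric form by which a given obstruction is tensored.

\begin{thm} \label{thm.eight}
For every $d\geq 5$ and $\sigma\in L^s_{d+1}(\Lambda)$, the structure $(8\sigma)\cdot X$ is invisible.
\end{thm}
\begin{proof}
For odd $d$ this follows from Lemma \ref{lem.lfinite} and Theorem \ref{thm.odd}. Let $d=2q$, $q\geq 3$, and $\varepsilon=(-1)^q$.
Recall Wall's realization of $\sigma$ \cite[Theorem 6.5]{wall}. Surgery on $n$ trivial $(q-1)$-spheres gives
$X\#n(S^q\times S^q)$, with a hyperbolic basis $e_i,f_i$ in which the $e_i$ are the belt spheres.
One then performs surgery on disjoint framed spheres representing a basis
$\sum_i(f_ia_{il}+e_ib_{il})$, $l=1,\ldots,n$, of a based Lagrangian. Here $a^*b=0$ in $Q_n(\Lambda)$.
For every symmetric integer $(8\times 8)$-matrix $S$ it follows that
\begin{equation} \label{equ.isotropic}
(1\otimes a)^*(S\otimes b)=S\otimes a^*b=0\in Q_{8n}(\Lambda).
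\end{equation}
If $S$ is unimodular, then $(1\otimes a,S\otimes b)$ is a based Lagrangian. It represents $S\otimes\sigma$, which is $\sigma$ times the signature of $S$.
Let $W$ be its realization for $S=E_8$, so that $M=(8\sigma)\cdot X$.

Let $N_1\subset X$ be a regular neighborhood of the $8n$ trivial spheres, joined by arcs to an embedded $2$-complex whose fundamental
group maps isomorphically to $\pi$. By general position, the attaching $q$-spheres meet the surgered copy of $N_1$ in small discs
transverse to the belt spheres. On each sphere, connect these discs by a tree of arcs and push the arcs into that copy.
This is possible because $\partial N_1$ carries $\pi$ and $2+q<2q$. If a sphere misses the copy, push a small disc into it.
Each sphere now meets $X-\interi N_1$ in a single disc. Let $N$ be the union of $N_1$ and the $q$-handles that have these discs as cores.
All surgeries of $W$ take place in $N$, after adding a collar, and both $N$ and $\partial N$ have fundamental group $\pi$.

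Given a symmetric matrix $S$, we construct a twist $j_S$ that does not move $N_1$. Working in $N$ with its collar, push fingers of the cores
through the trivial $(q-1)$-spheres, so that meridians of those spheres are added to the cores with coefficient matrix $S\otimes b$.
The meridians represent the classes $e_i$. Their parallel copies are disjoint and embedded, and they meet the original cores
according to the matrix $1\otimes a$. By (\ref{equ.isotropic}), all intersection and self-intersection numbers of the new cores vanish.
The Whitney trick in the complement of $N_1$ makes them disjoint and embedded, and thickening gives $j_S$.
Since $j_S$ is a homotopy equivalence and the spine of $N$ has codimension at least $3$, $C_{j_S}$ is an $h$-cobordism.
It has dimension $d\geq 6$ and is therefore invertible \cite[\S11]{milnor}.

Let $Q$ be the group of symmetric integer $(8\times8)$-matrices. Let $\Ja$ be generated by the twists $j_{\pm S}$, for $S$ in a basis of $Q$.
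Assign to a word $j$ in these generators the sum $\delta(j)$ of their matrices. As the twists do not move $N_1$,
the cobordism $W_j$ has Lagrangian data $(1\otimes a,(E_8+\delta(j))\otimes b)$.
Suppose that $M\to X$ is not invisible. By Lemmas \ref{lem.twist} and \ref{lem.e8}, there is a word $j$ with
$C_j\in\Gamma_0$ such that $E_8+\delta(j)$ is unimodular of signature zero. Then $M_j\to X$ is a simple homotopy equivalence and $W_j$ has
vanishing surgery obstruction. As before, this contradicts Lemma \ref{lem.twist}(1).
\end{proof}

\section{Exotic Smooth Structures}
\label{sec.exotic}

We now combine the two halves of the argument and draw consequences.

\begin{thm} \label{thm.main}
Let $X$ be a closed, connected, oriented, smooth manifold of dimension $d\geq 5$, and let $h:M\to X$ be a homotopy equivalence.
\begin{enumerate}
\item If $d$ is odd, then $h$ is invisible if and only if it is profinitely trivial.
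\item In every dimension, if $h$ is not profinitely trivial, then there is a finite-dimensional TFT over $X$, defined over $\cplx$, with
$Z(X,\id)=1$ and $Z(M,h)=0$. If $b_1(X)=0$, it can be taken to have values in super vector spaces.
\end{enumerate}
\end{thm}
\begin{proof}
Part (2) follows from Theorem \ref{thm.detection} and Propositions \ref{prop.recognizable} and \ref{prop.tft}.
Together with Theorem \ref{thm.odd}, it gives (1).
\end{proof}

When $X$ has few maps into it, the background can be summed out. The next theorem applies, for example, whenever the universal
cover of $X$ is a homotopy sphere.

\begin{thm} \label{thm.nobackground}
Suppose that $d$ is odd and that $\pi_i(X)$ is finite for all $i<d$. Let $M$ be a closed manifold homotopy equivalent to $X$.
Then $Z(M)=Z(X)$ for all oriented TFTs with values in complex super vector spaces if and only if some
homotopy equivalence $M\to X$ is profinitely trivial.
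\end{thm}
\begin{proof}
One implication is Theorem \ref{thm.odd}. For the other, suppose that no equivalence is profinitely trivial.
By the rational Hurewicz theorem, the degree homomorphism $\pi_d(X)\to\intg$ has finite kernel and nonzero image.
Obstruction theory then shows that there are finitely many homotopy classes of maps $M\to X$ of degree one.
Each is a homotopy equivalence. Indeed, it is onto, hence bijective, on the finite fundamental groups, and then it is onto, hence bijective, on the
finitely generated homology groups of the universal covers. Intersecting finitely many sets from Theorem \ref{thm.detection},
we get a recognizable set $\Pa$ of connected manifolds with $b_1=0$ that contains $(X,\id)$ and no $(M,g)$ with $\deg g=1$.

The elements of $\pi_d(X)$ are fillings of $S^{d-1}$ with the constant map. On them, $\Pa$-equivalence is compatible with addition,
so its classes are the cosets of a subgroup $\Pi$ of finite index. Write $\deg\Pi=t\intg$ with $t>0$.
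The set of manifolds over $X$ of degree $1$ modulo $t$ is recognizable, since a filling enters only through its relative
fundamental class modulo $t$. Let $\Pa'$ be its intersection with $\Pa$. If some $(M,g)$ were in $\Pa'$, then altering $g$ on a disc by
an element of $\Pi$ would give a map of degree one in $\Pa$. So no $(M,g)$ is in $\Pa'$.

A closed $(d-1)$-manifold has finitely many homotopy classes of maps to $X$. By Lemma \ref{lem.forget}, the oriented manifolds
underlying $\Pa'$ form a recognizable set. It contains $X$ but not $M$, and Proposition \ref{prop.tft}(2) applies.
\end{proof}

\begin{cor} \label{cor.tori}
For odd $d\geq 5$, every closed PL manifold homotopy equivalent to $T^d$ has a smoothing $M$ with $Z(M)=Z(T^d)$ for all oriented
finite-dimensional TFTs. For $d=5$ this equality holds for every closed smooth manifold homotopy equivalent to $T^5$.
In every dimension $d\geq 5$ it holds for some manifold that is homeomorphic, but not even PL homeomorphic, to $T^d$.
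\end{cor}
\begin{proof}
By the classification of Hsiang--Shaneson and Wall \cite[Ch.~15A]{wall}, the PL structure set of $T^d$ is $H^3(T^d;\intg/2)$,
and only the zero element has the standard torus as its source. Every element is obtained by letting a sum $\sigma$ of classes
$E_8\times T^{d-3}\in L^s_{d+1}(\intg[\intg^d])$ act, where $T^{d-3}$ runs through coordinate subtori.
Such a class is the tensor product of the quadratic form $E_8$ with the symmetric complex of the subtorus \cite{ranicki2}.
It vanishes over every finite quotient by Lemma \ref{lem.e8}. For odd $d$, the smooth structure $\sigma\cdot T^d$ is
therefore invisible. In dimension $5$, smoothings of PL manifolds are unique.

Finally, let $M^5$ be a nonstandard homotopy torus. It is homeomorphic to $T^5$ \cite{ks}, and $M^5\times T^{d-5}$ has a nonzero invariant
in $H^3(T^d;\intg/2)$. Apply the five-dimensional case to the theories $Z(-\times T^{d-5})$.
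\end{proof}

\begin{cor} \label{cor.infinite}
Let $d=4k+3\geq 7$, and suppose that $\pi$ is not torsion-free. Then there are infinitely many pairwise nonhomeomorphic
closed smooth manifolds $M$, simple homotopy equivalent to $X$, with $Z(M)=Z(X)$ for all oriented finite-dimensional TFTs.
\end{cor}
\begin{proof}
Chang and Weinberger \cite{changweinberger} construct a real-valued invariant $\tau_{(2)}$ of oriented homeomorphism types
and a nonzero homomorphism $\alpha:L^s_{d+1}(\Lambda)\to\real$ such that $\tau_{(2)}(\sigma\cdot X)-\tau_{(2)}(X)=\alpha(\sigma)$.
Choose $\sigma$ with $\alpha(\sigma)\neq 0$ and apply Theorem \ref{thm.eight} to its multiples.
\end{proof}

Recall that the concordance classes of smoothings of the topological manifold underlying $X$ form the finite abelian group $[X,\TopO]$ \cite{ks}.

\begin{cor} \label{cor.oddorder}
Let $d\geq 5$ be arbitrary, and let $\alpha\in[X,\TopO]$ have odd order. The smoothing $X_\alpha\to X$ is invisible if and only if
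$\alpha$ maps to zero in $[X,\GO]$.
\end{cor}
\begin{proof}
Necessity follows from Theorem \ref{thm.main}(2). Conversely, suppose that $\alpha$ maps to zero. It is $8$ times one of its own multiples, so
it is the image of $8\beta$ for some $\beta\in[X,\Omega(\GTop)]$.
The class $8\beta$ is represented by a topological normal map $W\to X\times I$ that is a homeomorphism on the boundary.
The vector bundle reduction over $X\times 0$ extends over $X\times I$ and smooths $W$, with ends $X$ and $X_\alpha$.
The surgery obstruction is additive in $\beta$, so that of $W$ is divisible by $8$. Apply Theorem \ref{thm.eight}.
\end{proof}

In the next statement, the invisibility of $bP_{4k}$ is the theorem of \cite{grw}.

\begin{cor} \label{cor.simplyconn}
Let $X$ be simply connected, $d\geq 5$. If $d\not\equiv 3\pmod 4$, then $h$ is invisible if and only if it is homotopic to a diffeomorphism.
If $d\equiv 3\pmod 4$, then the invisible structures are the collapse maps $X\#\Sigma\to X$ with $\Sigma\in bP_{d+1}$.
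\end{cor}
\begin{proof}
For even $d$, the group $L_{d+1}(\intg)$ is zero. For $d\equiv 1\pmod 4$, it is detected by the Arf invariant over $R=\intg/2$.
For $d\equiv 3\pmod 4$, it is generated by $E_8$, which vanishes over every finite quotient and acts by connected sum with the Milnor sphere.
Now use Theorem \ref{thm.main}.
\end{proof}

For infinite fundamental groups, the visible part of the Wall group can itself be infinite.

\begin{example} \label{ex.cappell}
Let $X=\real P^{d}\#\real P^{d}$ with $d=4k+1\geq 5$, so that $\pi=\langle u,v~|~u^2,v^2\rangle$ and $b_1(X)=0$.
Following Cappell \cite{cappell}, consider for odd primes $p$ the simple $(-1)$-quadratic forms
\[ \psi_p=\begin{pmatrix} u & 1\\ 0 & u(uv)^p\end{pmatrix}\in Q_2(\Lambda). \]
Let $\pi$ act on the vertices of a $p'$-gon, where $p'$ is an odd prime. Tensoring with the permutation module over $\intg/2$ and taking the
Arf invariant defines a homomorphism on $L^s_{d+1}(\Lambda)$ that factors through a finite quotient.
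Its value on $\psi_p$ is the parity of the number of vertices fixed by both diagonal entries. This is $1$ if $p=p'$ and $0$ otherwise.
So $L^s_{d+1}(\Lambda)$ has infinite image in $\prod_R L^s_{d+1}(R)$.

The common stabilizer of the structures $\sigma\cdot X$ is finitely generated, being the image of the normal invariants of $X\times I$
relative to the boundary. Its image in the product is finite by Lemma \ref{lem.lfinite}. By Theorem \ref{thm.main}(2), infinitely many of the
structures $\sigma\cdot X$ are pairwise separated by TFTs over $X$ with values in super vector spaces,
although all of them are simple and normally cobordant to the identity.
\end{example}

\end{document}
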